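# Instability of Anderson localization

Claude

*Autonomous unpublished manuscript*

### – Absolutely continuous spectrum via bounded perturbations –

**Abstract.** A rank one perturbation can turn the point spectrum of the Anderson model into singular continuous spectrum, but no trace class perturbation can produce absolutely continuous spectrum. This paper treats perturbations measured in the supremum norm. In dimension $d\ge2$, at any disorder, an arbitrarily small perturbation produces an interval of purely absolutely continuous spectrum. At strong disorder, a perturbation bounded by $8d+8$ makes the whole spectrum purely absolutely continuous. In dimension one we determine the exact distance from any bounded potential to the potentials having absolutely continuous spectrum.

## 1. Introduction

For a bounded real potential $V$ on $\mathbb Z^d$ set
$$H_V=\Delta+V,\qquad (\Delta u)(x)=\sum_{|y-x|=1}u(y).$$
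In the Anderson model the $V(x)$ are independent and identically distributed (i.i.d.). If they have a bounded density and the disorder is strong, then $H_V$ has pure point spectrum almost surely [1]. For the uniform distribution, recent preprints obtain pure point spectrum at every disorder in $d=2$ [14], and absolutely continuous (a.c.) spectrum at weak disorder in $d\ge3$ [13].

The stability of localization has been studied since [7] and [5] showed that rank one perturbations can produce singular continuous spectrum. This instability is weak [4], and by the Kato–Rosenblum theorem no trace class perturbation produces a.c. spectrum. The next problem is whether the absence of a.c. spectrum survives perturbations which are small in $\ell^\infty$. In $d=1$, pure point spectrum is generic in $\ell^\infty$ [3], and [11] gives an obstruction to a.c. spectrum which is stable in this norm. To our knowledge it has not been decided whether this is the only stable obstruction, nor what happens to the Anderson model in $d\ge2$. We answer both questions.

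**Theorem 1.** *Let $d\ge2$, let the $V(x)$ be bounded and i.i.d., and let $\varepsilon>0$. There is a nonempty open interval $I$ with the following property. For almost every $V$ there exists $W$, supported on a set of density zero and satisfying $\|W\|_\infty\le\varepsilon$, such that $I\subset\sigma(H_{V+W})$ and $H_{V+W}$ is purely a.c. on $I$.*

The second theorem removes all singular spectrum at a cost independent of the disorder.

**Theorem 2.** *Let $d\ge2$ and $V=\lambda\omega$, where the $\omega(x)$ are i.i.d. with a bounded density whose support is $[-1,1]$. There is $\lambda_0$ such that, for $\lambda\ge\lambda_0$ and almost every $V$, there exists $W$, supported on a set of density zero and satisfying*
$$\|W\|_\infty\le 8d+8,$$
*for which $H_{V+W}$ has purely a.c. spectrum. The spectrum is $[-\Lambda,\Lambda]$ with $\Lambda=\lambda+8d+4$.*

For $d=1$ let $\mathcal R_\pm(V)$ be the set of pointwise limits of $V(\cdot+n_j)$ with $n_j\to\pm\infty$, and define
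$$r_\pm(V)=\inf_{E\in\mathbb R}\ \sup_{V'\in\mathcal R_\pm(V)}\operatorname{dist}\big(E,\sigma(H_{V'})\big).$$

**Theorem 3.** *For every bounded potential $V$ on $\mathbb Z$,*
$$\inf\{\|W\|_\infty\,;\ \sigma_{ac}(H_{V+W})\ne\emptyset\}=\min\{r_+(V),r_-(V)\}.$$

**Remark 4.**

(i) In $d=1$ the potential of Theorem 2 almost surely has the constants $\pm\lambda$ among its limits, so $r_\pm\ge\lambda-2$. Hence Theorems 1 and 2 both fail in $d=1$.

(ii) If the hull of $V$ is minimal, then $r_\pm=0$. Thus the Fibonacci potential and the supercritical almost Mathieu potential are uniform limits of potentials with a.c. spectrum.

(iii) The perturbation $W$ depends on $V$. The interval in Theorem 1 lies just above $\sigma(H_V)$. We do not know whether the constant in Theorem 2 can be made arbitrarily small.

The outline of the method is as follows. Along a percolating path we tune distant sites to resonate at an energy $E$. Transmission through such chains is an old idea in physics [12], [15]. After rescaling the energy to a variable $\zeta$, the chain is described by
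$$J-\zeta+F(\zeta),$$
where $J$ is a Jacobi matrix at our disposal and $F$ is a small disordered error of infinite range. A chain is one-dimensional, so even a small error can localize it. We must therefore cancel the reflection exactly on an interval of energies. Put $\zeta=w+w^{-1}$ and regard the two Weyl solutions as one holomorphic function of $w$, as is customary for reflectionless operators (see e.g. [10]). On an annulus around $|w|=1$, the linearized equation for this function has just two obstructions per site. They are removed by the two coefficients of $J$.

Throughout the paper $|x|$ is the $\ell^1$ norm, $\delta_x$ is the unit vector at $x$, and $1_X$ is multiplication by the indicator of $X$. We write $G(z)=(H-z)^{-1}$, with kernel $G(x,y;z)$, and omit $z$ when $z=E$. We use the Combes–Thomas estimate [2]: if $\operatorname{dist}(E,\sigma(H))\ge g$, then
$$|G(x,y;z)|\le Ce^{-c|x-y|}\qquad(|z-E|\le g/2), \tag{1}$$
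where $C,c>0$ depend only on $d,g$. We also use the following consequence of the IMS localization formula. If on each cube of side $R$ the potential $V$ agrees with some $V'$ satisfying $\|H_{V'}\|\le M$, then
$$\|H_V\|\le M+C_d/R. \tag{2}$$

## 2. Reflectionless solutions

For a matrix $A=(A_{mn})_{m,n\in\mathbb Z}$ and $p\ge1$ set
$$\|A\|_p=\sum_n p^{|n|}\sup_m|A_{m,m+n}|.$$
This is a Banach algebra norm. It dominates the operator norm of $A$ on $\ell^2$, and on $\ell^1$ with weight $p^{|m|}$. For $a,b\in\ell^\infty(\mathbb Z)$ define
$$(J(a,b)\psi)_m=e^{a_m}\psi_{m+1}+e^{a_{m-1}}\psi_{m-1}+b_m\psi_m .$$
Let $\Omega$ be the image under the injective map $\zeta=w+w^{-1}$ of the sector
$$1/2<|w|<2,\qquad -3\pi/4<\arg w<-\pi/4. \tag{3}$$
Then $[-1,1]\subset\Omega\subset\{|\zeta|<3\}$. The set $\Omega\cap\mathbb C_+$ corresponds to $|w|<1$ and is connected.

**Lemma 5.** *There are absolute constants $\delta_0,C>0$ with the following property. Let $F(\zeta,a)$ be a matrix function, holomorphic for $|\zeta|<10$ and complex $a$ with $\|a\|_\infty<1$, real for real arguments, and satisfying $\|F\|_8\le\delta\le\delta_0$. Then there exist real $a,b$ with $\|a\|_\infty,\|b\|_\infty\le C\delta$, and a matrix $Z(\zeta)$ with entries holomorphic on $\Omega$, such that:*

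*(i) $|Z_{mn}|\le C3^{|m-n|}$ on $\Omega$, and $\operatorname{Im}Z_{00}>0$ on $[-1,1]$.*

*(ii) On a nonempty open subset of $\Omega\cap\mathbb C_+$, $Z(\zeta)$ is a bounded right inverse of*
$$D(\zeta)=J(a,b)-\zeta+F(\zeta,a).$$

**Proof.** Let $\mathcal B$ be the Banach algebra of Laurent series $\varphi=\sum_k\varphi^{(k)}w^k$ with $\varphi^{(k)}\in\ell^\infty(\mathbb Z)$, normed by $\sum_k2^{|k|}\|\varphi^{(k)}\|_\infty$. The shift $(S\varphi)_m=\varphi_{m+1}$ is an isometry of $\mathcal B$. We look for a solution of $D(w+w^{-1})\psi=0$ of the form
$$\psi_0=1,\qquad \psi_{m+1}=w\,e^{\varphi_m(w)}\psi_m .$$
After division by $\psi_m$ the equation reads
$$we^{a+\varphi}+w^{-1}S^{-1}e^{a-\varphi}+b-w-w^{-1}+\mathcal F(\varphi,a)=0, \tag{4}$$
where $\mathcal F_m=\sum_nF_{m,m+n}\psi_{m+n}/\psi_m$.

Suppose $\|\varphi\|<1$ and $\|a\|<1$. The sequence $(\psi_{m+n}/\psi_m)_m$ has $\mathcal B$-norm at most $(2e)^{|n|}\le8^{|n|}$. The $j$-th Taylor coefficient of $F$ in $\zeta$ has norm at most $\delta10^{-j}$, and $\|w+w^{-1}\|=4$. Hence $\mathcal F$ is a holomorphic map into $\mathcal B$ with $\|\mathcal F\|\le2\delta$.

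The other terms of (4) vanish at $X=(\varphi,a,b)=0$, and their linear part is
$$LX=w(a+\varphi)+w^{-1}S^{-1}(a-\varphi)+b .$$
Comparing coefficients, $LX=f$ is solved by
$$\varphi^{(j)}=\sum_{n\ge0}S^{-n}f^{(j+1+2n)},\qquad \varphi^{(-j)}=-\sum_{n\ge0}S^{n+1}f^{(-j-1-2n)}\qquad(j\ge1),$$
$$a+\varphi^{(0)}=f^{(1)}+S^{-1}\varphi^{(2)},\qquad a-\varphi^{(0)}=S\big(f^{(-1)}-\varphi^{(-2)}\big),$$
$$b=f^{(0)}-\varphi^{(-1)}+S^{-1}\varphi^{(1)} .$$
Because of the weights $2^{|k|}$, these formulas define a bounded right inverse $L^{-1}$.

Write (4) as $LX+Q(X)+\mathcal F(X)=0$, where $Q$ vanishes to second order. By Cauchy's estimate, $X\mapsto-L^{-1}(Q+\mathcal F)(X)$ is a contraction of a ball of radius $C\delta$ when $\delta$ is small. It preserves real coefficients. Its fixed point gives real $a,b$ and a solution $\varphi$ of (4). We may assume $e^{\|\varphi\|}\le3/2$.

Now let $w$ lie in (3). Both $\psi^+=\psi(w)$ and $\psi^-=\psi(1/w)$ are annihilated by $D(\zeta)$, and $|\psi^\pm_m/\psi^\pm_n|\le3^{|m-n|}$. Set
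$$Y_{mn}=\psi^+_m/\psi^+_n\quad(m\ge n),\qquad Y_{mn}=\psi^-_m/\psi^-_n\quad(m\le n).$$
For $m\ge n$ we have
$$(DY)_{mn}=\sum_{k<n}D_{mk}\Big(\frac{\psi^-_k}{\psi^-_n}-\frac{\psi^+_k}{\psi^+_n}\Big).$$
For $m<n$ the same formula holds with the sum over $k>n$ and the opposite sign. The part $J-\zeta$ contributes only when $m=n$, where it gives $w-w^{-1}+O(\delta)$. In every term $|m-k|=|m-n|+|n-k|$, so $F$ contributes $O(\delta8^{-|m-n|})$. Therefore
$$\|DY-(w-w^{-1})\|_4\le C\delta .$$
Since $|w-w^{-1}|\ge\sqrt2$ on (3), the matrix $DY$ is invertible in the norm $\|\cdot\|_4$.

Set $Z=Y(DY)^{-1}$. Its entries are holomorphic and bounded by $C3^{|m-n|}$, and $Z_{00}=(w-w^{-1})^{-1}+O(\delta)$. On the arc $|w|=1$ the main term has imaginary part at least $1/2$, which proves (i). If $|w|<2/3$, then $|Y_{mn}|\le(3|w|/2)^{|m-n|}$ and $Y$ is bounded, which proves (ii). ∎

## 3. Chains of resonators

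In this section we realize the operator of Lemma 5 inside a Schrödinger operator.

**Proposition 6.** *Given $d$ and $A,g,\gamma,\beta>0$, the following holds for all sufficiently large $\ell$. Set $h=e^{-\gamma\ell}$ and $\eta=h^{14}$. Let $H=H_U$ and $E\in\mathbb R$ satisfy $\|H-E\|\le A$ and $\operatorname{dist}(E,\sigma(H))\ge g$. Let $(x_k)_{k\in\mathbb Z}$ be sites such that*
$$|x_k-x_j|\ge\ell|k-j|,\qquad |G(x_k,x_k)|\ge1/\beta, \tag{5}$$
$$h^{11}\le|G(x_k,x_{k+1})|\le h^9,\qquad |G(x_k,x_j)|\le h^{15}\quad(|k-j|\ge2). \tag{6}$$
*Then there is a potential $T=\sum_kt_k1_{\{x_k\}}$ with the following properties.*

*(i) $|t_k+G(x_k,x_k)^{-1}|\le h$.*

*(ii) $H+T$ is purely a.c. on $I=(E-\eta,E+\eta)$, and the spectral measure of $\delta_{x_0}$ has positive density on $I$.*

*(iii) The circle $|z-E|=5\eta$ does not meet $\sigma(H+T)$.*

**Proof.** Constants depend only on $d,A,g,\gamma,\beta$. Define $\iota:\ell^2(\mathbb Z)\to\ell^2(\mathbb Z^d)$ by $\iota\delta_k=\delta_{x_k}$. We use parameters $s_k$ defined by $t_k^{-1}=s_k-G(x_k,x_k)$. For $z=E+\eta\zeta$ with $|\zeta|<10$ set
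$$M(z)=t^{-1}+\iota^*G(z)\iota ,$$
so that $M_{kk}(E)=s_k$. The operator $H+T-z$ is invertible if and only if $M(z)$ is, and then its inverse $R(z)$ satisfies
$$R=G-G\iota M^{-1}\iota^*G,\qquad \iota^*R\iota=t^{-1}-t^{-1}M^{-1}t^{-1}. \tag{7}$$

Put $p_k=G(x_k,x_{k+1})$ and $\kappa_m=\partial_zG(x_{2m},x_{2m};E)=\|G\delta_{x_{2m}}\|^2$. Then $A^{-2}\le\kappa_m\le g^{-2}$. For $\|a\|_\infty,\|b\|_\infty<1$ choose
$$s_{2m+1}=\frac{p_{2m}p_{2m+1}}{\eta\sqrt{\kappa_m\kappa_{m+1}}}\,e^{-a_m},\qquad s_{2m}=\frac{p_{2m}^2}{s_{2m+1}}+\frac{p_{2m-1}^2}{s_{2m-1}}-\eta\kappa_mb_m . \tag{8}$$
By (6), $ch^8\le|s_{2m+1}|\le Ch^4$ and $|s_{2m}|\le Ch^{10}$. Together with (5) this gives (i).

Split $M$ into the blocks $M_{ij}=(M_{2m+i,2n+j})_{m,n}$, $i,j\in\{0,1\}$. The following estimates are in $\|\cdot\|_8$. By (1), (5) and (6), the entries of $M(E)$ at distance at least two from the diagonal contribute at most
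$$C\sum_{n\ge2}8^n\min\{h^{15},Ce^{-c\ell n}\}\le Ch^{15}.$$
By (1) and Cauchy's estimate, $M'(z)$ and $M''(z)$ are bounded, and the off-diagonal part of $M'(z)$ is $O(e^{-c\ell})$. Let $\Pi$ be the bidiagonal matrix with $\Pi_{mm}=p_{2m}$ and $\Pi_{m,m-1}=p_{2m-1}$. As $\ell\to\infty$,
$$M_{00}=s_{\rm even}+\eta\zeta\kappa+o(\eta),\qquad M_{01}=M_{10}^{\,T}=\Pi+O(h^{14}),\qquad M_{11}=s_{\rm odd}+O(h^{14}).$$
Since $\Pi=O(h^9)$ and $s_{\rm odd}^{-1}=O(h^{-8})$, we get $M_{11}^{-1}=s_{\rm odd}^{-1}+O(h^{-2})$ and
$$M_{01}M_{11}^{-1}M_{10}=\Pi s_{\rm odd}^{-1}\Pi^T+O(h^{15}).$$
Substituting (8), the Schur complement becomes
$$\widehat M:=M_{00}-M_{01}M_{11}^{-1}M_{10}=-\eta\,\kappa^{1/2}\big(J(a,b)-\zeta+F(\zeta,a)\big)\kappa^{1/2}, \tag{9}$$
with $\|F\|_8=o(1)$ uniformly. The remainder $F$ does not depend on $b$. It is holomorphic in $(\zeta,a)$ and real for real arguments.

Fix $a,b$ by Lemma 5. Then $T$ is real, and $H+T-z$ is invertible exactly when $D(\zeta)$ is. Since $\|J+F\|<5$, we obtain (iii). By self-adjointness, $D(\zeta)$ is invertible on $\Omega\cap\mathbb C_+$. By Lemma 5(ii) and analytic continuation, its inverse has entries $Z_{mn}(\zeta)$ on all of this set.

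Fix $x\in\mathbb Z^d$, and let $u_0,u_1$ be the even and odd parts of $u=\iota^*G(z)\delta_x$. Then
$$u^TM^{-1}u=u_1^TM_{11}^{-1}u_1+v^T\widehat M^{-1}v,\qquad v=u_0-M_{01}M_{11}^{-1}u_1 .$$
By (1) and (5), $|u_k|\le C_xe^{-c\ell|k|}$, so $\sum_m8^{|m|}|v_m|$ is bounded uniformly in $z$. Lemma 5(i) and (7) now show that $R(x,x;z)$ is bounded for $\zeta\in\Omega\cap\mathbb C_+$. Hence $H+T$ is purely a.c. on $I$. Finally, (7) and (9) give
$$R(x_0,x_0;z)=t_0^{-1}+(t_0^2\eta\kappa_0)^{-1}Z_{00}(\zeta),$$
whose imaginary part is positive on $I$. ∎

The next lemma produces sites satisfying the second inequality of (5).

**Lemma 7.** *Let $\operatorname{dist}(E,\sigma(H))\ge g$, and let $B_k$ be disjoint sets of at most $N$ sites. Assume that for each $k$ there is a unit vector $f$ with $\|(H-E)f\|\le r$ such that $f$ and $(H-E)f$ are supported in $B_k$. Let $O$ be the block matrix with $O_{kj}=1_{B_k}G1_{B_j}$ for $k\ne j$ and $O_{kk}=0$.*

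*Given $\beta>0$, there is $C=C(g,N,r,\beta)$ such that, if $\|O\|\le1/C$, there is $u=\sum_ku_k1_{B_k}$ with $|u_k|\le r$ for which $G'=(H+u-E)^{-1}$ exists and satisfies:*

*(i) $\|G'\|\le C$, and each $B_k$ contains a site $x_k$ with $|G'(x_k,x_k)|\ge1/\beta$.*

*(ii) $|G'(x_k,x_j)|\le C(\|O_{kj}\|+\|O\|^2)$ for $k\ne j$.*

*(iii) If $E>\sup\sigma(H)$, then $u\ge0$ and $E>\sup\sigma(H+u)$.*

**Proof.** Set $\Gamma_k=1_{B_k}G1_{B_k}$. Since $f=\Gamma_k(H-E)f$, there is an eigenvalue $\mu_k$ of $\Gamma_k$ with $|\mu_k|=\|\Gamma_k\|\ge1/r$. Put $u_k=-(1-\delta)/\mu_k$ with $0<\delta<1$. Then $1+su_k\Gamma_k\ge\delta$ for $0\le s\le1$.

The matrix $(1+u_k\Gamma_k)^{-1}\Gamma_k$ has the eigenvalue $\mu_k/\delta$, and its eigenvalues of the opposite sign have modulus at most $1/g$. Its trace therefore has modulus at least $(r\delta)^{-1}-N/g$. Fix $\delta$ so that this exceeds $2N/\beta$. Then some diagonal entry has modulus at least $2/\beta$.

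Let $B=\bigcup_kB_k$, $\Gamma^0=\bigoplus_k\Gamma_k$ and $\Gamma=\Gamma^0+O$. For small $\|O\|$, the operator $1+s\Gamma u$ has a uniformly bounded inverse for $0\le s\le1$. Hence so does $H+su-E$. With $P=(1+u\Gamma^0)^{-1}$, which is block diagonal,
$$1_BG'1_B=(1+\Gamma u)^{-1}\Gamma=P\Gamma^0+POP+\mathcal E,\qquad \|\mathcal E\|\le C\|O\|^2 .$$
This proves (i) and (ii). In case (iii) we have $\mu_k<0$, and the top of $\sigma(H+su)$ cannot cross $E$ as $s$ increases. ∎

## 4. Percolation of resonators

Let $d\ge2$. Let the $U(x)$ be i.i.d. with values in a compact set $\mathcal S$, and suppose that $\operatorname{dist}(E,\sigma(H_U))\ge g$ for every $U\in\mathcal S^{\mathbb Z^d}$. Fix $K\in\mathbb N$ and $\alpha>0$. For $L\in K\mathbb N$ set $h=e^{-\alpha L/10}$, and let $Q(n,m)$ be the cube of side $\sqrt L$ centered at $(nL,mL/K,0,\dots,0)$. We assume that, for each fixed $n\ge1$ and $|m|\le2n$,
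$$\mathbb P\big(h^{10.4n}\le|G(x,y)|\le h^{9.6n}\ \text{ for all }x\in Q(0,0),\ y\in Q(n,m)\big)\to1 \tag{10}$$
as $L\to\infty$.

**Lemma 8.** *Assume (10). Let $\mathcal S'\subset\mathcal S$ be closed with $\mathbb P(U(0)\in\mathcal S')>0$, and let $N\in\mathbb N$. There is $L_0$ such that, for $L\ge L_0$ and each $\theta\in[0,1]$, almost surely there are integers $m_k=\theta k+O(\log(2+|k|))$, $k\in\mathbb Z$, with the following properties. Each $Q_k=Q(k,m_k)$ contains a cube of side $N$ on which $U\in\mathcal S'$. For $x\in Q_k$ and $y\in Q_j$,*
$$h^{10.5}\le|G(x,y)|\le h^{9.5}\quad(|k-j|=1),\qquad |G(x,y)|\le h^{16}\quad(|k-j|\ge2). \tag{11}$$

**Proof.** By (1) there is $n_0$, independent of $L$, such that the last inequality holds whenever $|k-j|>n_0$. By (1) and the resolvent identity there is $M$, independent of $L$, such that changing $U$ within $\mathcal S$ at distance more than $ML$ from $x$ changes $G(x,y)$ by at most $h^{17}$.

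Call $(k,m)$ *good* if some $U'\in\mathcal S^{\mathbb Z^d}$, equal to $U$ within distance $ML$ of $Q(k,m)$, has these two properties:

- $Q(k,m)$ contains a cube of side $N$ on which $U'\in\mathcal S'$.
- The inequalities in (10) hold for $U'$ between $Q(k,m)$ and $Q(k+n,m+m')$, for all $1\le n\le n_0$ and $|m'|\le2n$.

Otherwise call it *bad*. The probability of being good tends to $1$, and these events have a range of dependence bounded independently of $L$. Hence, for large $L$, any $j$ given points are all bad with probability at most $q^j$, where $q=1/18$.

We now follow the Lipschitz percolation argument of [6]. Relabel $(k,\lfloor\theta k\rfloor+j)$ as $(k,j)$. Call a point *reachable* if it is the end of a path which starts at height $j=0$ and uses the steps $(\pm1,-1)$, and the step $(0,1)$ onto bad points only. The path may be taken self-avoiding. If it ends at $(k,j)$ with $j\ge1$ and has $i$ diagonal steps, it visits at least $j+i$ distinct bad points. Thus $(k,j)$ is reachable with probability at most
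$$\sum_{i\ge0}3^{j+2i}q^{j+i}=2\cdot6^{-j}.$$
Let $\phi(k)-1$ be the largest reachable height above $k$. By the Borel–Cantelli lemma, $\phi(k)=O(\log(2+|k|))$. The point $(k,\phi(k))$ is good, since otherwise it would be reachable. The diagonal steps give $|\phi(k+1)-\phi(k)|\le1$.

Set $m_k=\lfloor\theta k\rfloor+\phi(k)$. Then $|m_{k+1}-m_k|\le2$, and (11) follows from the definition of good points. ∎

## 5. Proof of Theorem 1

Let $v$ be the maximum of the support $\mathcal S$ of $V(0)$. Set $r=\varepsilon/2$, $g=r/4$ and $E=v+2d+g$.

We first verify (10), using the subadditivity argument of [16]. The Neumann series expresses $-G(x,y)$ as the sum, over walks from $x$ to $y$, of the positive weights $\prod(E-V)^{-1}$. Keeping only the walks which visit $y$ gives
$$|G(x,x')|\ge\frac{|G(x,y)|\,|G(y,x')|}{|G(y,y)|}.$$
Since $|G|\le1/g$, the function $\rho(x,y)=-\log(g|G(x,y)|)$ is nonnegative and satisfies the triangle inequality. Keeping a single walk gives $\rho(x,y)\le C(1+|x-y|)$. By Kingman's theorem, $\rho(0,ne_1)/n$ converges almost surely to a constant $\alpha$, and $\alpha>0$ by (1). For $x\in Q(0,0)$ and $y\in Q(n,m)$ with $|m|\le2n$,
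$$|\rho(x,y)-\rho(0,nLe_1)|\le 2CnL/K+O(\sqrt L).$$
Hence (10) holds if $K\ge100C/\alpha$.

Choose $N$ so large that the interior of a cube of side $N$ supports a unit vector $f$ with $\|(\Delta-2d)f\|\le g$. If $V\ge v-g$ on this cube, then $\|(H_V-E)f\|\le3g<r$. Lemma 8 with $\theta=0$ and $\mathcal S'=\mathcal S\cap[v-g,v]$ provides such cubes $B_k\subset Q_k$. By (11) and (1), $\|O\|\le Ch^{9.5}$.

Apply Lemma 7 with $\beta=\varepsilon/4$. For large $L$, part (ii) of that lemma gives the upper bounds in (6) for $G'$. For the lower bound, part (iii) allows us to write
$$-G'=\int_0^\infty e^{-sE}e^{sH_{V+u}}\,ds .$$
The kernel of $e^{sH_{V+u}}$ is positive and increases with $u$. Therefore $|G'(x_k,x_{k+1})|\ge|G(x_k,x_{k+1})|\ge h^{11}$.

Now Proposition 6 applies to $U=V+u$, with $\ell=L/2$, $\gamma=\alpha/5$ and constants independent of $L$ and of the realization. Set $W=u+T$. Then $\|W\|_\infty\le r+\beta+h\le\varepsilon$, and $W$ is supported in $\bigcup_kB_k$, which has density zero. ∎

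## 6. Proof of Theorem 2

### 6.1. A chain at a given energy

Fix $E\in(-\Lambda,\Lambda)$ and set
$$U=V+4d\,\operatorname{sgn}(V-E),\qquad \operatorname{sgn}0=1.$$
Its values lie in $\mathcal S=\{u\,;\ |u|\le\lambda+4d,\ |u-E|\ge4d\}$. For every $X\subset\mathbb Z^d$, the resolvent $G_X$ at $E$ of the restriction of $H_U$ to $X$ has norm at most $1/(2d)$. The Schur formula then gives
$$\big|G_X(x,x)^{-1}-(U(x)-E)\big|\le1\qquad(x\in X). \tag{12}$$

Let $\nu=|x-y|\ge1$. Lemma 9 in the Appendix and Markov's inequality show that
$$\lambda^{-1.02\nu}\le|G(x,y)|\le\lambda^{-0.98\nu}$$
except on an event of probability at most $C\lambda^{1/2}(C\lambda^{-0.01})^\nu$. Here $C$ depends only on $d$ and the density of $\omega$. Choose $\lambda_0\ge6d+2$ with $C\lambda_0^{-0.01}\le1/2$.

Take $K=200$ and $\alpha=\log\lambda$. For the pairs $x,y$ in (10) and large $L$ we have $|\nu-nL|\le0.015\,nL$. A union bound over these polynomially many pairs proves (10).

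The event $|V(x)-E|\le8d+5$ has positive probability, and it coincides with $|U(x)-E|\le12d+5$. Lemma 8 with $N=1$ gives sites $x_k\in Q_k$ where it occurs. By (11) and (12), Proposition 6 applies with $\ell=L/2$ and $\beta=12d+6$. The resulting $T$ satisfies
$$|U(x_k)+t_k-E|\le2,\qquad \|U+T-V\|_\infty\le8d+7. \tag{13}$$

We claim that
$$\|H_U+t_k1_{\{x_k\}}\|\le\max\{\Lambda-1,\ |E|+h\}. \tag{14}$$
If $|E|\le\lambda+6d+1$, this follows from (13). Otherwise $|E|>\|H_U\|$, and the coupling $-G(x_k,x_k)^{-1}$ at $x_k$ creates the eigenvalue $E$. A rank one perturbation has at most one spectral point outside $[-\|H_U\|,\|H_U\|]$, so Proposition 6(i) gives (14).

Fix $L=L(E)$ so large that all of the above holds, and that the right side of (14) plus $4dC_d/L$ is less than $\Lambda$. Then $\eta(E)$ depends neither on $\theta$ nor on the realization.

### 6.2. Superposition of the chains

Cover $(-\Lambda,\Lambda)$ by countably many intervals $I_j=(E_j-\eta(E_j),E_j+\eta(E_j))$. For $E_j$ use the direction $\theta_j=1/j$, and denote the resulting objects by $L_j,U_j,T_j$. Fix a realization for which all these chains exist.

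The $j$-th chain stays within logarithmic distance of the line $\mathcal L_j=\mathbb R(1,\theta_j/K,0,\dots,0)$. Define the tube
$$\mathcal T_j=\{x\,;\ \operatorname{dist}(x,\mathcal L_j)\le|x|^{1/2}\},$$
which has density zero. For a radius $R_j$ set $\mathcal T_j'=\mathcal T_j\cap\{|x|>R_j\}$. Let $W_j$ be the sum of $(U_j-V)1_{\mathcal T_j'}$ and of those terms of $T_j$ whose site has its $L_j$-neighborhood inside $\mathcal T_j'$. Only finitely many terms of $T_j$ are omitted.

On a cube of side $L_j/(4d)$, either $|V+W_j|\le\lambda+4d$, or $V+W_j$ agrees with a potential appearing in (14). By (2), $\|H_{V+W_j}\|$ is bounded by a number less than $\Lambda$, independently of $R_j$.

Enumerate $\mathcal Z=\{0,1\}\times\mathbb Z^{d-1}$ as $z_1,z_2,\dots$. We choose $R_j$ and $0<\epsilon_j\le2^{-j}$ inductively so that
$$\sup_{|\xi_i|\le\epsilon_i}\Big\|H_V+\sum_{i\le j}\big(W_i+\xi_i1_{\{z_i\}}\big)\Big\|<\Lambda. \tag{15}$$
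As $R_j\to\infty$, the distance from $\mathcal T_j'$ to the earlier tubes $\mathcal T_i$ and sites $z_i$ tends to infinity, because the lines are distinct. By (2), adding $W_j$ therefore preserves the strict inequality when $R_j$ is large. We also require that $\mathcal T_j'$ be disjoint from the earlier tubes and have at most $2^{-j}R^d$ points in $\{|x|\le R\}$ for all $R$. Then we take $\epsilon_j$ small enough for (15).

Set
$$W^\xi=\sum_j\big(W_j+\xi_j1_{\{z_j\}}\big),\qquad H_\xi=H_V+W^\xi .$$
Then $W^\xi$ is supported on a set of density zero, and $\|W^\xi\|_\infty\le8d+8$ by (13). Taking the strong limit in (15) gives $\|H_\xi\|\le\Lambda$.

### 6.3. Persistence of the a.c. spectrum

Fix $j$ and $\xi$. Let $H^j=H_{U_j}+T_j$, and let $P$ be its spectral projection for $|z-E_j|<5\eta(E_j)$. The difference $q=H_\xi-H^j$ is a bounded potential, and it is summable on $\mathcal T_j$. With $G(z)=(H_{U_j}-z)^{-1}$, Proposition 6(iii) gives
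$$P=\frac1{2\pi i}\oint G(z)\,T_j\,(H^j-z)^{-1}\,dz .$$
For large $|k|$, the $k$-th site of the chain has distance at least $c|k|^{1/2}$ from the complement of $\mathcal T_j$. By (1), $(1-1_{\mathcal T_j})G(z)T_j$ is of trace class, uniformly on the contour. Hence $qP$ is of trace class.

It follows that $H_\xi$ differs by a trace class operator from $H^j+(1-P)q(1-P)$. The latter has $H^j|_{\operatorname{Ran}P}$ as a direct summand. By the Kato–Rosenblum theorem and Proposition 6(ii), the essential support of the a.c. part of $H_\xi$ contains $I_j$.

Thus, for every $\xi$, this essential support and the spectrum both equal $[-\Lambda,\Lambda]$. By Lemma 10 in the Appendix, $H_\xi$ is purely a.c. for almost every $\xi$. ∎

## 7. Proof of Theorem 3

We use two known results.

- (Last–Simon [11].) The a.c. spectrum of the restriction of $H_V$ to the right half-line is contained in $\sigma(H_{V'})$ for every $V'\in\mathcal R_+(V)$. The same holds on the left.
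- (Avila–Damanik [3].) For a dense set of $V\in\ell^\infty(\mathbb Z)$, the essential spectrum of $H_V$ is nowhere dense.

Suppose $E\in\sigma_{ac}(H_{V+W})$. Then $E$ belongs to the a.c. spectrum of one half-line restriction, say the right one. For each $V'\in\mathcal R_+(V)$, passing to a subsequence gives $W'$ with $\|W'\|_\infty\le\|W\|_\infty$ and $V'+W'\in\mathcal R_+(V+W)$. Hence $\operatorname{dist}(E,\sigma(H_{V'}))\le\|W\|_\infty$, and so $r_+\le\|W\|_\infty$.

For the converse we may assume $r_+\le r_-$, and replace $V$ by the even potential $V(|n|)$. Indeed, if a perturbation of this potential has a.c. spectrum, then so does one of its halves. That half, reflected if necessary, serves for the original $V$.

Fix $r>r_+$ and $0<\varepsilon<1$, and choose $E$ for which the supremum defining $r_+$ is less than $r$. Every limit potential $V'$ has a finitely supported unit vector $f$ with $\|(H_{V'}-E)f\|<r$. By compactness there is $N$ such that every sufficiently distant interval of $N$ sites contains the supports of $f$ and $(H_V-E)f$ for some unit vector $f$ with $\|(H_V-E)f\|<r$.

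By [3] and a small constant shift, there is $V_1$ with $\|V_1-V\|_\infty<\varepsilon$ and $E\notin\sigma(H_{V_1})$. Choose such intervals $B_k$ with bounded gaps, but so far apart that $\|O\|$ is small by (1). Lemma 7 for $H_{V_1}$, with $r+\varepsilon$ in place of $r$ and $\beta=\varepsilon$, gives $U$ such that
$$\|U-V\|_\infty\le r+2\varepsilon,\qquad E\notin\sigma(H_U).$$
Moreover, the Green function of $H_U$ satisfies $|G(x,x)|\ge1/\varepsilon>1$ on a set $X\subset\mathbb Z$ which is unbounded in both directions and has bounded gaps.

Write $G(x,y)=\psi_-(x)\psi_+(y)$ for $x\le y$, with the Weyl solutions $\psi_\pm$. For $y\in X$,
$$|\psi_+(y+1)/\psi_+(y)|=|G(y,y+1)/G(y,y)|\le\|G\| .$$
The difference equation therefore gives $|\psi_+(x)|\le C|\psi_+(y)|$ when $x$ is the preceding point of $X$, with a constant $C>1$. A symmetric statement holds for $\psi_-$. So, for $x'\in X$, the quantity $|G(x',y)|$ decreases by a factor at most $C$ each time $y$ moves to the next point of $X$ away from $x'$.

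Let $h$ be small and fix $x_0\in X$. For $k\ge0$ let $x_{k+1}$ be the first point of $X$ to the right of $x_k$ with $|G(x_k,x_{k+1})|\le h^{10}$. Define $x_{-1},x_{-2},\dots$ symmetrically. Then
$$h^{10}/C\le|G(x_k,x_{k+1})|\le h^{10},\qquad x_{k+1}-x_k\ge\frac{10\log(1/h)}{\log C}.$$
For $x<y<x'$ with $y\in X$ we have $G(x,x')=G(x,y)G(y,x')/G(y,y)$. Hence $|G(x_k,x_j)|\le h^{20}$ for $|k-j|\ge2$.

Thus (5) and (6) hold with $\gamma=(\log C)/10$ and $\ell=\gamma^{-1}\log(1/h)$. Proposition 6 yields a.c. spectrum for $U+T$, and $\|U+T-V\|_\infty\le r+4\varepsilon$. Letting $r\downarrow r_+$ and $\varepsilon\downarrow0$ completes the proof. ∎

## 8. Appendix

### 8.1. Moments of the Green function

The first estimate below is the usual fractional moment bound [1], [2].

**Lemma 9.** *Let the $U(x)$ be i.i.d. with density at most $A/\lambda$, and suppose $4d\le|U(x)-E|\le4\lambda$. There is $C=C(d,A)$ such that, for $\nu=|x-y|\ge1$,*
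$$\mathbb E|G(x,y)|^{1/2}\le(C\lambda^{-1/2})^\nu,\qquad \mathbb E|G(x,y)|^{-1/2}\le(C\lambda^{1/2})^{\nu+1}.$$

**Proof.** For every real $s$ we have
$$\mathbb E|U(x)-s|^{-1/2}\le C\lambda^{-1/2}. \tag{16}$$
By (12), $|G_X(x,x)|\le2/|U(x)-E|$. Iterate $\nu$ times the identity
$$G_X(x,y)=-G_X(x,x)\sum_{x'\in X,\ |x'-x|=1}G_{X\setminus\{x\}}(x',y).$$
This bounds $|G(x,y)|$ by a sum of at most $(2d)^\nu$ products, each consisting of $\nu$ factors $2/|U(\cdot)-E|$ at distinct sites. The first estimate follows from (16).

For the second, take a shortest lattice path $\pi$ from $x$ to $y$. Let $Y$ be its outer boundary, so that $|Y|\le2d(\nu+1)$. Condition on $U$ outside $Y$, and put $G^0=G_{\mathbb Z^d\setminus Y}$. The Schur formula gives
$$G(x,y)=G^0(x,y)+p_x^T\mathcal D^{-1}p_y,\qquad \mathcal D=(U-E)|_Y+\Gamma,$$
where $p_x,p_y,\Gamma$ do not depend on $U|_Y$ and $\|\Gamma\|\le4d$. Hence $\mathcal P=G(x,y)\det\mathcal D$ is affine in each variable $U(s)$, $s\in Y$, and the coefficient of $\prod_{s\in Y}U(s)$ is $G^0(x,y)$. Applying (16) to one variable at a time, we obtain
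$$\mathbb E|\mathcal P|^{-1/2}\le(C\lambda^{-1/2})^{|Y|}\,|G^0(x,y)|^{-1/2}.$$

The path $\pi$ is a component of $\mathbb Z^d\setminus Y$, and $H_U$ restricted to it is tridiagonal. Therefore
$$|G^0(x,y)|=\big|\det(H_U|_\pi-E)\big|^{-1}\ge(6\lambda)^{-\nu-1}.$$
Since $|\det\mathcal D|\le(8\lambda)^{|Y|}$, the factors $\lambda^{\pm|Y|/2}$ cancel and the second estimate follows. ∎

### 8.2. Absence of singular spectrum

The following is a case of the theory of Jakšić and Last [8]. We include their argument in the form needed here.

**Lemma 10.** *Let $H_\xi=H_U+\sum_j\xi_j1_{\{z_j\}}$, where $z_j$ enumerates $\mathcal Z$ and the $\xi_j$ are independent and uniform on $[-\epsilon_j,\epsilon_j]$. Suppose that, for every $\xi$, the spectrum and the essential support of the a.c. part both equal a fixed compact interval $I$. Then $H_\xi$ is almost surely purely a.c.*

**Proof.** The vectors $\delta_x$, $x\in\mathcal Z$, form a cyclic family, since $H_\xi$ generates the remaining hyperplanes one after another. In this proof $G$ denotes the boundary value at $E+i0$.

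For each $\xi$ and almost every $E\in I$, all $G(x,y)$ exist and are finite, and $\operatorname{Im}G(y,y)>0$ for some $y\in\mathcal Z$. Also $G(x,y)\ne0$ for almost every $E$. Indeed, $G(x,y;z)$ is of bounded type in $\mathbb C_+$, and it is not identically zero because $\langle\delta_x,H_\xi^{|x-y|}\delta_y\rangle>0$.

Fix $x\in\mathcal Z$. Suppose that for some $E$ and $y\in\mathcal Z$,
$$\operatorname{Im}G(x,x)=0,\qquad \operatorname{Im}G(y,y)>0,\qquad G(x,y)\ne0. \tag{17}$$
Since $\operatorname{Im}G$ is positive semidefinite, $G(x,y)$ is real. Changing the potential at $y$ by $s\ne0$ turns $\operatorname{Im}G(x,x)$ into
$$\frac{s^2G(x,y)^2\operatorname{Im}G(y,y)}{|1+sG(y,y)|^2}>0 .$$
So, with $E$ and the other variables fixed, (17) holds for at most one value of the variable at $y$. By Fubini's theorem, almost surely $\operatorname{Im}G(x,x)>0$ for almost every $E\in I$.

The set of $E$ where $G(x,x)$ is finite with positive imaginary part does not depend on the variable at $x$. The spectral measure of $\delta_x$ is a.c. on this set. Its complement in $I$ is Lebesgue null, so by spectral averaging [9] it has zero spectral measure for almost every value of that variable. Hence almost surely all $\delta_x$, $x\in\mathcal Z$, have purely a.c. spectral measures, and cyclicity completes the proof. ∎
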